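# Finite-time blowup for the sine-Gordon equation in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the real scalar equation $u_{tt}-\Delta u+\sin u=0$ on $\mathbb R^d$. Its smooth solutions are known to be global for $d\le9$, while for $d\ge11$ Tao has constructed systems with bounded smooth nonlinearities whose solutions blow up. We prove that the sine-Gordon equation itself fails to be globally regular in every sufficiently high dimension: there are smooth, radial, compactly supported data whose solutions become unbounded in finite time. Among smooth radial data supported in a fixed annulus, blowup occurs on a set that is open and dense for the $C^m\times C^{m-1}$ norm, whenever $(d+7)/4\le m<(d-5)/2$.

The same conclusions hold if $\sin u$ is replaced by any non-zero real trigonometric polynomial that vanishes at the origin.

## 1. Introduction

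Our subject is the regularity of real-valued solutions of the sine-Gordon equation

$$u_{tt}-\Delta u+\sin u=0,\qquad u(0)=u_0,\quad u_t(0)=u_1, \tag{1.1}$$

with $u_0,u_1\in C_c^\infty(\mathbb R^d)$. Such data give rise to a unique smooth solution on a maximal interval $[0,T^\star)$. By the energy estimate and Moser's inequality $\|\sin u\|_{H^s}\le C(\|u\|_{L^\infty})\|u\|_{H^s}$, the time $T^\star$ can be finite only if $u$ becomes unbounded.

The global regularity problem asks whether $T^\star$ is always infinite. We show that in high dimensions it is not. This may be unexpected, since the nonlinearity is bounded together with all its derivatives, the conserved energy is non-negative, and the equation is globally well posed in $H^1\times L^2$.

The study of global classical solutions of $u_{tt}-\Delta u+f(u)=0$ goes back to Jörgens [7]. When $f$ is smooth with bounded derivatives, the work of Heinz & von Wahl [5], Pecher [9], and Brenner & von Wahl [2] gives global regularity for $d\le9$. The obstacle in higher dimensions is that $u\mapsto f(u)$ does not preserve Sobolev spaces of intermediate order, as observed by Dahlberg [3].

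Tao [14] showed that this obstacle is real for systems. For each $d\ge11$ he found $f\colon\mathbb R^2\to\mathbb R^2$, with all derivatives bounded, for which a smooth solution blows up. He names (1.1) as the model equation of this class, but his nonlinearity is built to fit a prescribed solution, so the method does not apply to a given $f$. For scalar equations with non-negative energy, Shao, Wei & Zhang [12] have recently obtained blowup for $f(u)=u^p$ with $d\ge4$ and $p$ large and odd, following their work on the complex-valued case [11]. These results depend on the supercritical growth of $f$. As far as we know, blowup has not previously been proved for any scalar equation of this form in which $f$ has bounded derivatives.

We use a lower bound on the Duhamel term, as in the non-existence theorem of Laister, Robinson, Sierżęga & Vidal-López [8] for $u_t-\Delta u=f(u)$. They work with one height and one small ball at a time. On that ball they compare the solution with a linear solution, substitute once into the Duhamel term, and obtain a lower bound that exceeds the norm the solution is assumed to have. The argument needs neither convexity nor homogeneity of $f$, and it never has to describe the singularity. Both features are essential for (1.1).

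Our argument differs in two main ways. First, the height and the ball cannot be fixed in advance. We let the solution select them, by maximising a weighted supremum and rescaling in the manner of Gidas & Spruck [4] and Poláčik, Quittner & Souplet [10]. Second, neither the kernel nor the nonlinearity has a sign, so we must exclude cancellation in the Duhamel term. For this we use the radial weight $|x|^{(d-1)/2}$, which in high dimensions allows one stationary point to dominate all others of the same frequency.

The outcome is an a priori estimate (Theorem 4.3). Smooth radial solutions whose data are supported in a fixed annulus, with about $d/4$ derivatives bounded, must satisfy

$$|x|^\gamma|u(t,x)|\le \text{const}$$

for an exponent $\gamma$ close to $1$. Linear focusing violates this estimate for data with almost $d/2$ bounded derivatives, and blowup follows (Theorem 4.4). We do not determine the smallest dimension in which blowup occurs; the threshold that the proof provides is very large.

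Section 2 collects estimates for radial linear waves, with attention to their dependence on $d$. The lower bound on the Duhamel term is proved in Section 3 and applied to (1.1) in Section 4. Section 5 deals with trigonometric polynomials, and Section 6 lists some remaining questions.

## 2. Bounds on radial solutions of the linear wave equation

We always take $d\ge40$ and set

$$\kappa=\frac{d-1}2,\qquad k=\lfloor\kappa/2\rfloor,\qquad \gamma=\frac\kappa k-1,$$

so that

$$1\le\gamma<2,\qquad k(\gamma+1)=\kappa,\qquad \kappa\ge k+5. \tag{2.1}$$

Radial functions are regarded as functions of $t$ and $r=|x|$. We write $\nabla=(\partial_t,\partial_r)$ and $\Box=\partial_t^2-\partial_r^2-\frac{d-1}r\partial_r$.

The letters $C$ and $c$ denote positive *absolute* constants, and "$d$ large" means that $d$ exceeds an absolute constant. Constants hidden in the symbol $\lesssim$ may depend on $d$, on the number of derivatives taken, and on other fixed quantities, but never on the index of a sequence.

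We begin with the usual formulae for integration along rays.

**Lemma 2.1.** *Let $z$ be smooth and radial on $[0,4]\times\mathbb R^d$, and put*

$$w=r^\kappa z,\qquad \mathcal N=r^\kappa\Box z-\kappa(\kappa-1)r^{\kappa-2}z.$$

*If $t\ge0$, $r>0$ and $t+r\le4$, then*

$$(w_t+w_r)(t,r)=-\int_0^r\mathcal N(t+r-\rho,\rho)\,d\rho, \tag{2.2}$$

$$(w_t-w_r)(t,r)=(w_t-w_r)\big(0,(r-t)_+\big)+\int_{(r-t)_+}^r\mathcal N(t-r+\rho,\rho)\,d\rho. \tag{2.3}$$

*Proof.* We have $w_{tt}-w_{rr}=\mathcal N$, and $\nabla w=0$ on $r=0$. Integrate along the two characteristics through $(t,r)$. ∎

The following linear waves will arise as limits of rescaled solutions of (1.1).

**Definition 2.2.** A *profile* is a function $U\in C^2(\mathbb R\times(0,\infty))$ such that $r^\gamma|U|\le1$ and $U(t,|x|)$ solves the free wave equation on $\mathbb R^{1+d}$ in the sense of distributions.

The next lemma shows that in high dimensions $U_{rr}$ and $U_{rt}$ are small compared with $d$.

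**Lemma 2.3.** *Every profile satisfies*

$$r^{\gamma+1}|U_r|\le C,\qquad r^{\gamma+2}\big(|U_{rr}|+|U_{rt}|\big)\le C\sqrt d. \tag{2.4}$$

*Proof.* Let $P_rg(t)$ be the mean of $g(t+r\theta_1)$ over $\theta\in S^{d-1}$. Ásgeirsson's theorem [1] (see also [6, §7.3]) states that if $v$ is smooth on $\mathbb R^d\times\mathbb R^d$ and $\Delta_xv=\Delta_yv$, then $v(\cdot,0)$ and $v(0,\cdot)$ have the same mean over each sphere centred at the origin.

If $V$ is a smooth radial free wave, we apply this to $V(t+y_1,x)$ and find that $V(\cdot,r)=P_rV(\cdot,0)$. Hence $P_\rho V(\cdot,r)=P_rV(\cdot,\rho)$. Mollifying $U$ with a kernel that is radial in $x$ and passing to the limit gives

$$P_\rho U(\cdot,r)=P_rU(\cdot,\rho),\qquad r,\rho>0. \tag{2.5}$$

Put $D=-i\,d^{-1/2}\partial_t$. Then $P_r=J(rD)$, where $J$ is the Fourier transform of the even probability density

$$p_d(x)=c_d\,(1-x^2/d)_+^{(d-3)/2}$$

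of $\sqrt d\,\theta_1$. This density has variance one, so $J(\xi)\ge1/2$ for $|\xi|\le1$. The constants $c_d$ are bounded. Since $(d-3)/2-8\ge d/4$, differentiation gives

$$|p_d^{(j)}(x)|\le C(1+|x|)^8e^{-x^2/4},\qquad 0\le j\le8.$$

Therefore $|J^{(j)}(\xi)|\le C(1+|\xi|)^{-8}$ for $0\le j\le3$.

Choose $\eta_0\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and let $\eta_j(\xi)=\eta_0(2^{-j}\xi)-\eta_0(2^{1-j}\xi)$ for $j\ge1$. By (2.5),

$$U(\cdot,r)=\sum_{j\ge0}m_j(D,r)\,U(\cdot,2^{-j}),\qquad m_j(\xi,r)=\frac{\eta_j(\xi)J(r\xi)}{J(2^{-j}\xi)}.$$

Let $\frac12\le r\le2$ and $\alpha+\beta\le2$. The symbol $\xi^\alpha\partial_r^\beta m_j$ is supported in $|\xi|\le2^j$, and both it and its first $\xi$-derivative are bounded by $C2^{-6j}$. Its $H^1$ norm, and hence the $L^1$ norm of its convolution kernel, is at most $C2^{-5j}$.

As $|U(\cdot,2^{-j})|\le4^j$, we may sum to obtain $|D^\alpha\partial_r^\beta U(\cdot,1)|\le C$. This gives (2.4) at $r=1$. The general case follows because the class of profiles is invariant under

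$$U(t,r)\mapsto r_*^\gamma\,U(t_*+r_*t,\,r_*r),\qquad t_*\in\mathbb R,\ r_*>0. \tag{2.6}$$

∎

We call $(t,r)$ a *resonance* of $U$ if $U_t=U_r$ there, that is, if $U$ is stationary along the incoming ray $t+r=\text{const}$. Set

$$\nu(U)=\sup\{r^{\gamma+1}|U_r(t,r)|:\ (t,r)\text{ is a resonance}\}.$$

This quantity is at most $C$ and is invariant under (2.6). We say that $U$ is *centred* if $(0,1)$ is a resonance and

$$\nu(U)\ge\tfrac12,\qquad |U_r(0,1)|\ge(1-d^{-1})\,\nu(U).$$

**Corollary 2.4.** *Let $d$ be large. Any profile with $|U(0,1)|=1$ can be made centred by a transformation (2.6).*

*Proof.* It suffices to show that $\nu(U)\ge1/2$, and we may assume that $U(0,1)=1$. Since $r^\gamma U$ has a maximum at $(0,1)$, we have $U_t=0$ and $U_r=-\gamma$ there.

On the segment $r=1$, $0\le t\le4/d$, Lemma 2.3 gives $U_r\le-3/4$ and

$$\partial_t(U_t-U_r)=(d-1)U_r+U_{rr}-U_{rt}\le-d/2.$$

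Since $U_t-U_r=\gamma\in[1,2)$ at $t=0$, the segment contains a resonance. ∎

## 3. A lower bound on the Duhamel term

By (2.2), a source $\sin(AU)$ contributes to the incoming wave through the integral of $r^\kappa\sin(AU)$ along incoming rays. For large $A$ this integral is governed by the resonances. We first describe a centred profile near its distinguished resonance. Put

$$a=d^{-3/4},\qquad\sigma=d^{-2},\qquad Q=\{(s,r):\ |s-1|\le2\sigma,\ |r-1|\le2a\}.$$

**Lemma 3.1.** *Let $d$ be large, let $U$ be a centred profile, and set $W(s,r)=U(s-r,r)$.*

*(i) On $Q$ we have $cd\le|W_{rr}|\le Cd$. For $|s-1|\le2\sigma$, the function $W_r(s,\cdot)$ has exactly one zero $r(s)$ in $[1-2a,1+2a]$, and $|r(s)-1|\le8\sigma$.*

*(ii) The function $\Theta(s)=W(s,r(s))$ is $C^2$, with $\frac13<|\Theta'|\le C$ and $|\Theta''|\le C\sqrt d$.*

*(iii) At every resonance with $r\ge1+a$ we have $|U_r|<\min|\Theta'|$.*

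*Proof.* Let $\omega=U_r(0,1)$, so that $2/5\le|\omega|\le C$. At the points $(s-r,r)$ with $(s,r)\in Q$, Lemma 2.3 gives $|U_r-\omega|\le Cd^{-1/4}$. The wave equation then gives $|U_{tt}-d\omega|\le Cd^{3/4}$.

Since $W_{rr}=U_{tt}-2U_{rt}+U_{rr}$ and $W_{sr}=U_{rt}-U_{tt}$, both $|W_{rr}|$ and $|W_{sr}|$ lie between $d|\omega|/2$ and $2d|\omega|$ on $Q$. As $W_r(1,1)=0$, this proves (i). It also shows that $r(s)$ is $C^1$ with $|r'|\le4$.

Next, $\Theta'(s)=W_s(s,r(s))$ is the common value of $U_t$ and $U_r$ at the resonance $(s-r(s),r(s))$. Thus (2.4) yields

$$|\Theta''|\le C\sqrt d,\qquad |\Theta'-\omega|\le Cd^{-3/2},$$

which proves (ii). Finally, at a resonance with $r\ge1+a$,

$$|U_r|\le\nu(U)(1+a)^{-2}\le\frac{|\omega|}{(1-d^{-1})(1+a)^2}\le(1-a)|\omega|<\min|\Theta'|.\qquad∎$$

We now test the Duhamel term against an oscillation adapted to this resonance. Resonances further out have the wrong frequency, by (iii). Those further in may have the right frequency, but the weight $r^\kappa$ makes their contribution small.

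**Proposition 3.2.** *Let $d$ be large and let $A_n,T_n\to\infty$. Suppose that the real functions $U_n$ are $C^2$ on $\{r>0,\ |t|+r\le T_n\}$, converge in $C^2_{\rm loc}$ to a centred profile $U$, and satisfy*

$$r^3|\nabla U_n|+r^4|\nabla^2U_n|\le d^3,\qquad|\Box U_n|\le1\qquad\text{for } r\le1. \tag{3.1}$$

*Then there are $\chi\in C_c^\infty(\frac12,\frac32)$ and, for large $n$, smooth real functions $\Phi_n$ satisfying*

$$|\Phi_n'|\ge\tfrac13,\qquad|\Phi_n^{(j)}|\lesssim A_n^{2(j-1)/3}\quad(j\ge1)\qquad\text{on }\operatorname{supp}\chi, \tag{3.2}$$

*with the following property. If $\zeta\in C_c^\infty([0,\infty))$ equals $1$ on $[0,2]$ and*

$$I_n=\iint_{r>0}\chi(t+r)\,e^{-iA_n\Phi_n(t+r)}\,\zeta(r)\,r^\kappa\sin\big(A_nU_n(t,r)\big)\,dt\,dr, \tag{3.3}$$

*then $\liminf_{n\to\infty}A_n^{1/2}|I_n|>0$.*

*Proof.* We write $A=A_n$ and $W_n(s,r)=U_n(s-r,r)$. By Lemma 3.1, for large $n$ the function $W_n(s,\cdot)$ has a unique critical point $r_n(s)$ with $(s,r_n(s))\in Q$. Moreover $r_n(s)\to r(s)$ uniformly, and $\Theta_n(s)=W_n(s,r_n(s))$ converges to $\Theta$ in $C^2$.

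Define $\Phi_n$ on $|s-1|\le\sigma$ by mollifying $\Theta_n$ with an even kernel at scale $A^{-2/3}$. Then (3.2) holds, $\Phi_n\to\Theta$ in $C^2$, and

$$A|\Phi_n-\Theta_n|\lesssim A^{-1/3}. \tag{3.4}$$

Choose $0\le\chi\le1$ supported in $|s-1|\le\sigma$, equal to $1$ on $|s-1|\le\sigma/2$, with $|\chi'|\le C/\sigma$.

Write $\zeta=\zeta_1+\zeta_2+\zeta_3$, with smooth terms supported in $\{r\le1-a\}$, $\{|r-1|\le2a\}$ and $\{r\ge1+a\}$ respectively. We arrange that $0\le\zeta_1\le1$ and $|\zeta_1'|\le C/a$. Let $I_n=I_n^1+I_n^2+I_n^3$ be the corresponding decomposition.

Expanding the sine produces the two phases

$$\Psi(t,r)=\pm U_n(t,r)-\Phi_n(t+r).$$

The operator $(1+A|\nabla\Psi|^2)^{-1}(1-i\nabla\Psi\cdot\nabla)$ leaves $e^{iA\Psi}$ unchanged. One integration by parts therefore gives

$$\left|\iint b\,e^{iA\Psi}\right|\le C\iint\frac{|b|\,(1+|\nabla^2\Psi|)+|\nabla b|\,|\nabla\Psi|}{1+A|\nabla\Psi|^2} \tag{3.5}$$

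for $b=\chi(t+r)\zeta_j(r)r^\kappa$. The factor $r^\kappa$ removes the boundary term at $r=0$.

*The central part.* Let $\epsilon$ be the sign of $W_{rr}$ on $Q$. We claim that, uniformly for $s\in\operatorname{supp}\chi$,

$$A^{1/2}e^{\mp iA\Theta_n(s)}\int\zeta_2(r)\,r^\kappa e^{\pm iA W_n(s,r)}\,dr\ \longrightarrow\ e^{\pm i\epsilon\pi/4}q(s), \tag{3.6}$$

where

$$q(s)=r(s)^\kappa\left(\frac{2\pi}{|W_{rr}(s,r(s))|}\right)^{1/2}.$$

To see this, substitute $r=r_n(s)+A^{-1/2}x$. On $|x|\le X$, the $C^2$ convergence implies that $A(W_n-\Theta_n)$ tends uniformly to $\frac12W_{rr}(s,r(s))x^2$. On each of the two remaining intervals, the $x$-derivative of the phase is monotone and at least $cdX$ in modulus. By van der Corput's lemma [13, Chapter VIII], their contribution is $\lesssim1/X$. Letting $n\to\infty$ and then $X\to\infty$ gives (3.6).

It follows that

$$2iA^{1/2}I_n^2=e^{i\epsilon\pi/4}\int\chi q\,e^{iA(\Theta_n-\Phi_n)}\,ds-e^{-i\epsilon\pi/4}\int\chi q\,e^{-iA(\Theta_n+\Phi_n)}\,ds+o(1).$$

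The first integral tends to $\int\chi q$, by (3.4). The second tends to zero: approximate $\chi q$ in $L^1$ by a smooth function and integrate by parts, using $\Theta_n+\Phi_n\to2\Theta$ in $C^2$ and $|\Theta'|>1/3$. Since $r(s)^\kappa\ge(1-8\sigma)^\kappa\ge1/2$, we conclude that

$$\lim_{n\to\infty}A^{1/2}|I_n^2|=\frac12\int\chi q\ge c\,d^{-5/2}. \tag{3.7}$$

*The outer part.* A critical point of the limiting phase $\pm U(t,r)-\Theta(t+r)$ is a resonance at which $|U_r|=|\Theta'(t+r)|$. By Lemma 3.1(iii), there is no such point in the compact support of $\chi(t+r)\zeta_3(r)$. So $|\nabla\Psi|$ is bounded below there for large $n$, and (3.5) gives

$$|I_n^3|\lesssim A^{-1}. \tag{3.8}$$

*The inner part.* By (3.1) and Lemma 3.1(ii), the numerator in (3.5) is now at most $Cd^5r^{\kappa-4}$. For $\rho\le1$ let

$$\Pi_\rho=\{(t,r):\ \rho/2\le r\le\rho,\ |t+r-1|\le\sigma\}.$$

We claim that

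$$\big|\{(t,r)\in\Pi_\rho:\ |\nabla\Psi|\le\delta\}\big|\le Cd^3\rho^{-4}\delta\qquad\text{for all }\delta>0. \tag{3.9}$$

We may assume that $\delta\le1/100$. At any point of the set in (3.9),

$$|(\partial_t-\partial_r)U_n|\le2\delta,\qquad|\partial_rU_n|\ge\tfrac14.$$

Divide the intersection of $\Pi_\rho$ with a line $t-r=\text{const}$ into at most $Cd^3\rho^{-4}$ segments of length at most $\rho^4/(200d^3)$. If such a segment meets the set, then (3.1) gives $|\partial_rU_n|\ge1/8$ on the whole segment. There,

$$\big|(\partial_t+\partial_r)(\partial_t-\partial_r)U_n\big|=\Big|\frac{d-1}r\,\partial_rU_n+\Box U_n\Big|\ge1.$$

The set therefore occupies a length of at most $C\delta$ in each segment, and integration over the lines proves (3.9).

By (3.9) and the layer-cake formula,

$$\iint_{\Pi_\rho}\frac{dt\,dr}{1+A|\nabla\Psi|^2}\le Cd^3\rho^{-4}A^{-1/2}.$$

Summing over $\rho=2^{-j}(1-a)$, $j\ge0$, we obtain

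$$A^{1/2}|I_n^1|\le Cd^8(1-a)^{\kappa-8}\le Cd^8e^{-d^{1/4}/4}. \tag{3.10}$$

For $d$ large, the right-hand side of (3.10) is less than half that of (3.7). Together with (3.8), this completes the proof. ∎

## 4. Blowup for the sine-Gordon equation

### 4.1. Derivative bounds

**Definition 4.1.** We denote by $\mathcal D$ the space of pairs $(u_0,u_1)$ of real, smooth, radial functions supported in $\{1\le|x|\le5\}$, and write

$$\|(u_0,u_1)\|_m=\|u_0\|_{C^m}+\|u_1\|_{C^{m-1}}.$$

An element of $\mathcal D$ is *regular* if the corresponding solution of (1.1) has $T^\star>4$.

By uniqueness these solutions are radial. Put $\Gamma_S=\{t\ge0,\ r\ge0,\ t+r\le S\}$. In this subsection and the next, implicit constants may depend on the bound $B$ for the data.

**Lemma 4.2.** *Let $u$ be a solution of (1.1) with regular data satisfying $\|(u_0,u_1)\|_{k+2}\le B$.*

*(i) We have $u=0$ on $\Gamma_1$, and $|u|\lesssim r^{1-d/2}$ for $0\le t\le4$.*

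*(ii) For $0\le t\le\frac12$, all derivatives of $r^\kappa u$ of order at most $k+2$ are $\lesssim1$.*

*(iii) There is $M_0=M_0(d,B)\ge1$ such that if $S\le4$, $M\ge M_0$ and $r^\gamma|u|\le M$ on $\Gamma_S$, then on $\Gamma_S$*

$$r^{\gamma+1}|\nabla u|+r^{\gamma+2}|\nabla^2u|\le Cd^2M, \tag{4.1}$$

$$|\partial_t^{k+1}u|\lesssim M^kr^{1-\kappa}. \tag{4.2}$$

*Proof.* Part (i) follows from finite speed of propagation, conservation of energy, and the radial inequality $|v(r)|\lesssim r^{1-d/2}\|\nabla_xv\|_{L^2}$.

For $t\le1/2$, the function $w=r^\kappa u$ is supported in $\frac12\le r\le6$ and solves

$$w_{tt}-w_{rr}=-r^\kappa\sin(r^{-\kappa}w)-\kappa(\kappa-1)r^{-2}w.$$

It is bounded by (i). Each application of d'Alembert's formula gains one derivative, up to the order controlled by the data. This proves (ii).

For (iii) we apply Lemma 2.1 to $z=\partial_t^ju$ with $0\le j\le k$. If $(t,r)\in\Gamma_S$, both paths of integration lie in $\Gamma_S$. The initial term in (2.3) vanishes unless $r\ge1$, and is bounded by (ii). Consequently, if $|z|\le E(r)$ and $|\Box z|\le H(r)$ on $\Gamma_S$, then

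$$|\nabla z|\le \frac{C\kappa E(r)}r+\frac C{r^{\kappa}}\int_0^r\big(\kappa^2\rho^{\kappa-2}E(\rho)+\rho^\kappa H(\rho)\big)\,d\rho+K \tag{4.3}$$

on $\Gamma_S$, where $K=K(d,B)\ge1$.

Take $M_0=K$ and put $G=Mr^{-\gamma-1}$. Using (4.3) with $j=0$, $E=rG$ and $H=1$ gives $|\nabla u|\le CdG$. Using it with $j=1$ and $E=H=CdG$ gives $|\nabla u_t|\le Cd^2G/r$. The equation then bounds $u_{rr}$, and (4.1) follows.

We now show by induction that

$$|\partial_t^ju|\lesssim E_j:=Gr^{1-j}+rG^{j-1},\qquad1\le j\le k+1. \tag{4.4}$$

The case $j=1$ has been proved. Since $r\le4$ and $M\ge1$, both $r^{-1}$ and $r$ are $\lesssim G$, so $E_j\lesssim G^j$. If (4.4) holds up to some order $j\le k$, the chain rule therefore gives $|\partial_t^j\sin u|\lesssim G^j$.

Apply (4.3) with $E$ and $H$ equal to multiples of $E_j$ and $G^j$. The powers of $\rho$ in the integrand are

$$\kappa-\gamma-j-2,\qquad\kappa-1-(j-1)(\gamma+1),\qquad\kappa-j(\gamma+1),$$

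all of which are non-negative by (2.1). Hence

$$|\partial_t^{j+1}u|\lesssim E_j/r+rG^j\lesssim E_{j+1},$$

which completes the induction. Finally, (2.1) gives

$$E_{k+1}=Mr^{-\gamma-1-k}+M^kr^{1-\kappa}\lesssim M^kr^{1-\kappa}.\qquad∎$$

### 4.2. An a priori bound for smooth solutions

**Theorem 4.3.** *There is an absolute constant $d_0$ with the following property. For every $d\ge d_0$ and $B>0$ there is $M^\star=M^\star(d,B)$ such that every solution of (1.1) with regular data and $\|(u_0,u_1)\|_{k+2}\le B$ satisfies*

$$r^\gamma|u|\le M^\star\qquad\text{on }\Gamma_3.$$

A heuristic calculation, with $\gamma=1$, explains why this should hold. Suppose that $r|u|$ has a large maximum $M$, attained at a small radius $\ell$, so that $u$ has size $A=M/\ell$ there. Then $\sin u$ oscillates at frequency $\lambda=A/\ell$. By stationary phase in (2.2), it creates an incoming wave for which $w_t+w_r$ has size $\ell^{\kappa+1}A^{-1/2}$.

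When this wave reaches the radius $1/\lambda$, its amplitude is $\ell^2A^{\kappa-3/2}$, so that

$$r|u|\approx\ell^3A^{\kappa-5/2}=M^3A^{\kappa-11/2}.$$

For $d\ge12$ this exceeds the supposed maximum. In the proof, Proposition 3.2 supplies the lower bound on the new wave, and (4.2) expresses the fact that such a wave cannot be present.

*Proof of Theorem 4.3.* Suppose that there are solutions $u_n$ satisfying the hypotheses for which $\max_{\Gamma_3}r^\gamma|u_n|\to\infty$. We usually omit the index $n$.

*Step 1: choice of the ball.* Put $\mathcal M(S)=\max_{\Gamma_S}r^\gamma|u|$, which is finite for $S\le4$. As in Borel's growth lemma, for large $n$ there is an $S\ge3$ such that, with $L=\log\mathcal M(S)$,

$$S+L^{-4}\le4,\qquad\mathcal M(S+L^{-4})\le(1+L^{-1})\,\mathcal M(S). \tag{4.5}$$

Indeed, set $S_0=3$, $L_j=\log\mathcal M(S_j)$ and $S_{j+1}=S_j+L_j^{-4}$. As long as the second inequality fails, we have $L_{j+1}\ge L_j+1/(2L_j)$, and so $L_j^2\ge L_0^2+j$. The $S_j$ then remain below $3+\sum_{j\ge0}(L_0^2+j)^{-2}$, which is less than $4$. The process must stop because $\mathcal M(4)<\infty$.

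Let $M=\mathcal M(S+L^{-4})$, and let $(t_0,\ell)\in\Gamma_S$ be a point at which $\mathcal M(S)$ is attained. By Lemma 4.2(i), $t_0\ge1-\ell$ and $\ell^{d/2-1-\gamma}\lesssim e^{-L}$. Hence

$$M\to\infty,\qquad \ell L^4\to0. \tag{4.6}$$

The bounds (4.1) and (4.2) hold on $\Gamma:=\Gamma_{S+L^{-4}}$.

*Step 2: the solution is almost linear on the ball.* Set

$$A=M\ell^{-\gamma},\qquad U_n(t,r)=A^{-1}u(t_0+\ell t,\ell r),\qquad T_n=(2\ell L^4)^{-1}.$$

Then $A,T_n\to\infty$, and on $\{|t|+r\le T_n\}$ we have

$$r^\gamma|U_n|\le1,\qquad r^{\gamma+1}|\nabla U_n|+r^{\gamma+2}|\nabla^2U_n|\le Cd^2,\qquad\Box U_n=-\frac{\ell^2}A\sin(AU_n). \tag{4.7}$$

In particular (3.1) holds, and a subsequence converges in $C^1_{\rm loc}(\mathbb R\times(0,\infty))$ to a limit $U$.

The convergence holds in $C^2_{\rm loc}$ as well. To see this, use the rescaled forms of (2.2) and (2.3) for $z=\partial_tU_n$. On a fixed compact set the initial term is absent for large $n$, and

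$$|z|\lesssim r^{-\gamma-1},\qquad|\Box z|\lesssim\ell^2r^{-\gamma-1}.$$

The integrals involving $\Box z$ tend to zero uniformly. Those involving $z$ converge uniformly, because $z$ converges locally uniformly and the contribution from small $\rho$ is uniformly small. Thus $\nabla\partial_tU_n$ converges locally uniformly, and by the equation so does $\partial_r^2U_n$.

Since $|x|^{-\gamma}$ is locally integrable on $\mathbb R^d$, we may pass to the limit in the equation in (4.7) in the sense of distributions. So $U$ is a profile, and $|U(0,1)|=1$ by (4.5).

Let $(t_*,r_*)$ be given by Corollary 2.4. Replace $(t_0,\ell)$ by $(t_0+\ell t_*,\ell r_*)$, and redefine $A$, $U_n$ and $T_n$ by the same formulae. As $t_*$ and $r_*$ do not depend on $n$, (4.6) and (4.7) remain true for large $n$, and now

$$\tfrac34\le t_0\le S+o(L^{-4}).$$

The new limit is centred, so Proposition 3.2 applies. Let $\chi$ and $\Phi_n$ be the functions that it provides.

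*Step 3: the Duhamel identity.* Put $R_0=t_0-\frac14$ and $w=r^\kappa u$. For $|s-t_0|\le3\ell$, the segment $\{(s-\rho,\rho):0\le\rho\le R_0\}$ lies in $\Gamma$. By (2.2),

$$\int_0^{R_0}\rho^\kappa\sin u(s-\rho,\rho)\,d\rho=(w_t+w_r)(s-R_0,R_0)-\kappa(\kappa-1)\int_0^{R_0}\rho^{\kappa-2}u(s-\rho,\rho)\,d\rho. \tag{4.8}$$

We integrate this against

$$\psi(s)=\chi\Big(\frac{s-t_0}\ell\Big)\exp\Big(-iA\,\Phi_n\Big(\frac{s-t_0}\ell\Big)\Big).$$

Let $R\ge2$ be a constant to be chosen below, independent of $n$. Take a smooth cutoff $0\le\zeta\le1$ with $\zeta=1$ on $[0,R]$ and $\zeta=0$ on $[2R,\infty)$. On the left of (4.8), write $1=\zeta(\rho/\ell)+(1-\zeta(\rho/\ell))$. The first part contributes exactly $\ell^{\kappa+2}I_n$, with $I_n$ as in (3.3). We show that all the other terms are of smaller order.

*Step 4: the remaining terms.* Put

$$\lambda=\frac A\ell=M\ell^{-\gamma-1},\qquad\mu=\lambda^{1-\frac1{8(k+1)}},\qquad\mathcal E=M^k\mu^{-k-1}.$$

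Since $A\ge1/\ell\ge1$, we have $M\le\lambda\le A^2$ and $\mu\ge A^{2/3}/\ell$. By (2.1), $M^k\lambda^{-k}=\ell^\kappa$, and so

$$\lambda^{-k-1}\le\mathcal E=\ell^{\kappa+1}A^{-1}\lambda^{1/8}\le\ell^{\kappa+1}A^{-3/4}. \tag{4.9}$$

We use the following non-stationary phase estimate, obtained by $N$ integrations by parts. Suppose that $g$ is supported in an interval of length $\ell$ on which $\Psi$ is real and

$$|g^{(j)}|\lesssim\mu^j\ \ (j\ge0),\qquad|\Psi'|\ge\lambda/8,\qquad|\Psi^{(j)}|\lesssim\lambda\mu^{j-1}\ \ (j\ge2).$$

Then

$$\Big|\int g\,e^{i\Psi}\,ds\Big|\lesssim\ell\,(\mu/\lambda)^N. \tag{4.10}$$

Taking $N$ large, the right-hand side is at most $\ell\lambda^{-k-2}\le\ell\mathcal E/M$. By (3.2), the amplitude and phase of $\psi$ satisfy these hypotheses, and the derivative of its phase has modulus at least $\lambda/3$.

Fix a real $\varphi\in C_c^\infty(-1,1)$ with integral one and vanishing moments of orders $1,\dots,k$. For a function $v(s)$, let $v^\flat=\mu\varphi(\mu\,\cdot)*v$. Since $1/\mu\le\ell$, Taylor's theorem gives

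$$|v-v^\flat|\lesssim\mu^{-k-1}\sup_{|s-t_0|\le3\ell}|v^{(k+1)}(s)|\qquad\text{on }\operatorname{supp}\psi. \tag{4.11}$$

(a) *The boundary term.* Let $v(s)=(w_t+w_r)(s-R_0,R_0)$. The time $s-R_0$ is close to $1/4$, so $v$ is bounded in $C^{k+1}$ by Lemma 4.2(ii). Applying (4.10) to $v^\flat$ and (4.11) to $v-v^\flat$, we obtain $|\int\psi v\,ds|\lesssim\ell\mathcal E$.

(b) *The linear term.* Let $v_\rho(s)=u(s-\rho,\rho)$. By (4.2) and (4.11),

$$|v_\rho-v_\rho^\flat|\lesssim\mathcal E\rho^{1-\kappa}\qquad\text{on }\operatorname{supp}\psi. \tag{4.12}$$

Also $|(v_\rho^\flat)^{(j)}|\lesssim M\rho^{-\gamma}\mu^j$, so (4.10) gives $|\int\psi v_\rho^\flat\,ds|\lesssim\ell\mathcal E\rho^{-\gamma}$. Together these yield

$$\Big|\int\psi v_\rho\,ds\Big|\lesssim\ell\mathcal E\rho^{1-\kappa}.$$

We use this for $\rho\ge1/\lambda$, and the bound $|v_\rho|\le M\rho^{-\gamma}$ for $\rho\le1/\lambda$. By (2.1) and (4.9),

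$$\int_0^{R_0}\rho^{\kappa-2}\Big|\int\psi v_\rho\,ds\Big|\,d\rho\lesssim\ell\mathcal E\log\lambda+\ell M\lambda^{\gamma+1-\kappa}\lesssim\ell\mathcal E\log\lambda.$$

(c) *The source outside the ball.* For $\rho\ge R\ell$, (4.1) gives $|v_\rho'|\le Cd^2R^{-2}\lambda$. We fix $R$ so large that, on $\operatorname{supp}\psi$,

$$|(v_\rho^\flat)'|\le\lambda/8,\qquad|(v_\rho^\flat)^{(j)}|\lesssim\lambda\mu^{j-1}\quad(j\ge2).$$

We may then add $\pm v_\rho^\flat$ to the phase of $\psi$ and apply (4.10). This gives $|\int\psi\sin v_\rho^\flat\,ds|\lesssim\ell\mathcal E$. Since the sine is Lipschitz, (4.12) now implies that

$$\int_{R\ell}^{R_0}\rho^\kappa\Big|\int\psi\sin v_\rho\,ds\Big|\,d\rho\lesssim\ell\mathcal E\int_0^4(\rho^\kappa+\rho)\,d\rho\lesssim\ell\mathcal E.$$

Substituting (a)–(c) into (4.8), we find that $\ell^{\kappa+2}|I_n|\lesssim\ell\mathcal E\log\lambda$. By (4.9),

$$A^{1/2}|I_n|\lesssim A^{-1/4}\log A\to0.$$

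This contradicts Proposition 3.2. ∎

### 4.3. Data that violate the bound

A small incoming wave train is enough to break the estimate of Theorem 4.3. This gives our main result.

**Theorem 4.4.** *Let $d\ge d_0$, and let $m$ be an integer with*

$$\frac{d+7}4\le m<\frac{d-5}2.$$

*Then the regular data are nowhere dense in $(\mathcal D,\|\cdot\|_m)$. In particular, there are radial $u_0,u_1\in C_c^\infty(\mathbb R^d)$, with $\|(u_0,u_1)\|_m$ arbitrarily small, for which the smooth solution of (1.1) satisfies*

$$T^\star\le4\qquad\text{and}\qquad\limsup_{t\uparrow T^\star}\|u(t)\|_{L^\infty}=\infty.$$

*Proof.* The assumption on $m$ implies that $k+2\le m<\kappa-2$. Fix a real $\phi\in C_c^\infty(1,2)$ equal to $1$ near $3/2$. For small $h>0$ put

$$g_h(t)=h^{-2}\phi(t)\cos\Big(\frac{t-3/2}h\Big),\qquad V_h(t,r)=P_rg_h(t).$$

Being an average of plane waves, $V_h$ is a smooth radial free wave. Its data at $t=0$ vanish for $r\le1$, and

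$$V_h(\tfrac32,h)\ge h^{-2}\cos1\ge\tfrac12h^{-2}. \tag{4.13}$$

The Fourier transform of a smooth density on $S^{d-1}$ is bounded by a multiple of $|\xi|^{-\kappa}$, with a constant depending on finitely many derivatives of the density [13, Chapter VIII]. Hence

$$|\nabla^jV_h|\lesssim h^{\kappa-2-j}r^{-\kappa}\qquad\text{for }0<r\le5. \tag{4.14}$$

Let $\mathbf v_h\in\mathcal D$ be the data of $V_h$, multiplied by a fixed smooth cutoff equal to $1$ for $r\le4$ and to $0$ for $r\ge5$. Then $\|\mathbf v_h\|_m\lesssim h^{\kappa-2-m}\to0$.

Suppose that the closure of the set of regular data has non-empty interior. It then contains a ball centred at a regular datum $\mathbf u^0$, whose solution we call $u^0$. For all small $h$ we can choose a regular datum $\mathbf u^h$ with

$$\|\mathbf u^h-\mathbf u^0-\mathbf v_h\|_m\le h^{\kappa-2}.$$

These data are bounded in $\|\cdot\|_{k+2}$. By Theorem 4.3, their solutions $u^h$ satisfy

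$$h^\gamma|u^h(\tfrac32,h)|\le M^\star, \tag{4.15}$$

with $M^\star$ independent of $h$.

On the other hand, $z=u^h-u^0-V_h$ satisfies $|\Box z|\le|z|+|V_h|$. Its data on $\{r\le4\}$ have $H^1\times L^2$ norm $\lesssim h^{\kappa-2}$. By (4.14), and since $2\kappa=d-1$, we also have $\|V_h(t)\|_{L^2(|x|\le4)}\lesssim h^{\kappa-2}$. The energy inequality in the cone $\Gamma_4$ and Gronwall's lemma give

$$\|z(\tfrac32)\|_{H^1(|x|\le2)}\lesssim h^{\kappa-2}.$$

By the radial Sobolev inequality,

$$|z(\tfrac32,h)|\lesssim h^{1-d/2}h^{\kappa-2}=h^{-3/2}.$$

Since $u^0$ is bounded, (4.13) shows that $u^h(\frac32,h)\ge\frac14h^{-2}$ for small $h$. This contradicts (4.15), because $\gamma<2$.

Thus every neighbourhood of zero contains data that are not regular. The final assertion follows from the continuation criterion recalled in the introduction. ∎

The energy bound $|u|\lesssim r^{1-d/2}$ holds up to $T^\star$, so these solutions become unbounded only at the spatial origin. The upper restriction on $m$ is within a few derivatives of the best possible, since data that are small in $H^s\times H^{s-1}$ with $s>d/2$ are regular by the standard local theory.

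## 5. Results for trigonometric polynomials

The argument also covers, for example, the double sine-Gordon equation and (1.1) with the opposite sign.

**Theorem 5.1.** *Let $f$ be a non-zero real trigonometric polynomial with $f(0)=0$. There is $d_0(f)$ such that, for $d\ge d_0(f)$, Theorems 4.3 and 4.4 hold for*

$$u_{tt}-\Delta u+f(u)=0.$$

*Proof.* Write $f(u)=\sum_{|j|\le p}f_je^{iju}$ with $p\ge1$ and $f_p\ne0$, and allow all constants to depend on $f$. Since $|f(u)|\le C|u|$, Gronwall's lemma replaces conservation of energy in Lemma 4.2(i). The rest of that lemma, Steps 1–3 of Theorem 4.3, and the proof of Theorem 4.4 use only that $f(0)=0$ and that $f$ and its derivatives are bounded.

In (3.3) and in the definition of $\psi$, replace $\Phi_n$ by $p\Phi_n$. The phases in Proposition 3.2 become $jU_n-p\Phi_n(t+r)$ with $|j|\le p$. The term $j=0$ has no critical point and is $\lesssim A^{-1}$ by (3.5). For $j\ne0$ we consider the three parts in turn.

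- In the central part, $j=p$ gives (3.7). Every other term is $o(A^{-1/2})$, because $(j-p)\Theta'$ does not vanish.
- In the outer part there are no critical points, because $|jU_r|<p\min|\Theta'|$ at every resonance with $r\ge1+a$.
- In the inner part, $|\nabla\Psi|\le\delta\le1/100$ still implies $|(\partial_t-\partial_r)U_n|\le2\delta$ and $|\partial_rU_n|\ge1/4$. So (3.10) holds.

Finally, in Step 4(c) we add $jv_\rho^\flat$ to the phase of $\psi$. The derivative of the resulting phase has modulus at least $p\lambda/3-p\lambda/8\ge\lambda/8$, so (4.10) applies as before. ∎

## 6. Concluding remarks

We have shown that smooth solutions of

$$u_{tt}-\Delta u+\sin u=0$$

can become unbounded in finite time in all sufficiently high dimensions. The proof uses a single substitution into the Duhamel term, at the scale where $|x|^\gamma|u|$ is largest, and does not follow the successive generations of waves that presumably form the singularity.

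The main remaining question is the smallest dimension in which (1.1) admits blowup. Our $d_0$ could be computed, but it must be large enough for the right-hand side of (3.10) to fall below that of (3.7). The heuristic in Section 4.2 suggests that the mechanism already operates when $d=12$. Reaching such dimensions would require a different way of excluding cancellation between resonances.

Since the argument is by contradiction, it gives no blowup rate or description of the solution near $T^\star$. It also leaves open whether the blowup is stable under non-radial perturbations.

Finally, Theorem 5.1 relies on the existence of a highest harmonic. It would be natural to seek, in the spirit of [8], a condition on a general smooth $f$ with bounded derivatives that is necessary and sufficient for global regularity in every dimension.
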